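\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\id}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tO}{\widetilde O}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\bth}{\boldsymbol\theta}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Gross--Pitaevskii Theory for the Nelson Model]{Gross--Pitaevskii Theory for the Nelson Model at Fixed Coupling}
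\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ bosons with hard cores, coupled to a massive scalar field by the renormalized Nelson Hamiltonian. The coupling constant is arbitrary and independent of $N$, so every particle carries a cloud of field quanta. We prove that on lengths of order $N$ and times of order $N^2$ a condensate of these dressed particles follows the Gross--Pitaevskii equation. Its coefficients are the effective mass of one dressed particle and the scattering length of two. The condensate fraction of the bare particles is the quasi-particle weight $Z<1$. We assume a strict no-binding condition, and we verify it at every coupling when the repulsion between the particles is strong enough.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

The Nelson model \cite{Nel} describes non-relativistic particles that emit and absorb the quanta of a scalar field, which we call mesons. Its many-particle dynamics has been analyzed in the mean-field regime, where the coupling constant is $N^{-1/2}$. For the model without ultraviolet cutoff, Ammari and Falconi \cite{AF} derived the Schr\"odinger--Klein--Gordon equations in this regime. Falconi, Lampart, Leopold and Mitrouskas \cite{FLLM} obtained a rate of convergence and constructed the Bogoliubov theory of the fluctuations. These works show that renormalization leaves no trace in the mean-field equations. At such a weak coupling a single particle is almost bare.

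In a physical gas the coupling does not decrease when particles are added. Each particle binds a cloud of mesons and becomes a quasi-particle, a polaron, whose mass and interactions may be far from the bare ones. A dilute gas of polarons is expected to behave as an ordinary Bose gas with renormalized parameters. In this paper we prove this for the time evolution of a condensate, with no ultraviolet cutoff and no smallness assumption on the coupling. The effective equation is the Gross--Pitaevskii equation, and the dressing appears in it through three non-perturbative constants.

\subsection{The Nelson Hamiltonian with hard cores}

Let $\cF$ be the bosonic Fock space over $L^2(\R^3,dy)$, with vacuum $\Omega$ and number operator $\cN$. We work in position space. Put $\omega=\sqrt{1-\Delta}$, $H_f=\dG(\omega)$ and $\phi(h)=a(h)+a^*(h)$, and write $h_x=h(\cdot-x)$. Let $v$ be the distribution with Fourier transform $(1+k^2)^{-1/4}$. For a fixed $g\in\R\setminus\{0\}$, the formal Hamiltonian is
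\begin{equation}\label{eq:H}
\sum_{k=1}^N\big(-\Delta_k+g\,\phi(v_{x_k})\big)+H_f+\sum_{j<k}V(x_j-x_k).
\end{equation}
Here $V$ is real and even, and $|V(x)|\le Ce^{-c|x|}$. One gives meaning to \eqref{eq:H} by introducing an ultraviolet cutoff, subtracting $N$ times the divergent self-energy, and removing the cutoff \cite{Nel,GW}. For $V=0$ and $g=N^{-1/2}$ this is the operator of \cite{FLLM}.

At fixed $g$ and without repulsion the ground state energy is of order $-N^3$ \cite{MM}. We therefore give the particles a hard core of diameter $r_0>0$. That is, we restrict the closed form of the renormalized operator to vectors that vanish almost everywhere outside
\[
\mathcal D_N=\{X=(x_1,\dots,x_N):\ |x_j-x_k|>r_0\text{ for }j\ne k\}.
\]
The resulting self-adjoint operator on $L^2(\mathcal D_N;\cF)$ is denoted by $H_N$.

The operator $H_1$ decomposes into fibers $H(P)$ of total momentum $P$. Let $E(P)=\inf\sigma(H(P))$ and $E=\inf\sigma(H_1)$. By Lemma~\ref{lem:polaron}, $H(0)$ has a unique normalized ground state $\psi^{\rm ph}$, and
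\begin{equation}\label{eq:kappaZ}
E(P)=E+\kappa P^2+O(|P|^4),\quad \kappa\in(0,1],\qquad Z:=|\langle\Omega,\psi^{\rm ph}\rangle|^2\in(0,1).
\end{equation}
So $1/\kappa$ is the ratio of the effective mass to the bare mass, and $Z$ is the quasi-particle weight.

With $d_k=\min_{j\neq k}|x_j-x_k|$, we assume that there is $\delta_0>0$ such that
\begin{equation}\label{eq:S}\tag{S}
H_N-NE\ \ge\ \delta_0\sum_{k=1}^N d_k^{-4}\qquad\text{for all }N\ge2 .
\end{equation}
This says that polarons do not bind, with a small margin. It takes the place of the usual assumption that the interaction is repulsive. It can be met at every coupling.

\begin{proposition}\label{prop:S}
For every $g$, condition \eqref{eq:S} holds in each of the following cases.
\begin{enumerate}
\item[(i)] $V\ge0$, and $r_0$ exceeds a constant that depends only on $g$.
\item[(ii)] $r_0>0$ is arbitrary and $V(x)\ge C_0e^{-c_0|x|}$, where $c_0,C_0>0$ depend only on $g$ and $r_0$.
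\end{enumerate}
\end{proposition}

\subsection{Main results}

\noindent\textbf{Scattering length.} Under \eqref{eq:S}, the equation $(H_2-2E)\fs=0$ has a translation invariant solution that approaches two polarons at rest as $|x_1-x_2|\to\infty$. It minimizes the energy per unit volume among states with this asymptotic behavior. We define the scattering length $\fa$ by calling the minimum $8\pi\kappa\fa$; see \eqref{eq:a} for the precise formula. Without the field this is the usual variational definition.

\medskip
\noindent\textbf{Gross--Pitaevskii approximation.} For $\Psi\in L^2(\mathcal D_N;\cF)$ normalized and symmetric in the particles, let $\gamma^{(k)}_\Psi$ be the $k$-particle reduced density matrix of the rescaled state $N^{3N/2}\Psi(NX)$. The field is traced out, and the trace equals one. We write $\rightharpoonup$ for weak-$*$ convergence in the trace class.

\begin{theorem}\label{thm:main}
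Let $g\neq0$ and assume \eqref{eq:S}. Then $\fa>0$. Let $u\in H^1(\R^3)$ with $\|u\|_{L^2}=1$, and let $u_t$ solve
\begin{equation}\label{eq:GP}
i\partial_tu_t=-\kappa\Delta u_t+8\pi\kappa\fa\,|u_t|^2u_t,\qquad u_0=u.
\end{equation}
Let $\Psi_N$ be normalized symmetric states with
\begin{equation}\label{eq:hyp}
\sup_N\,N\langle\Psi_N,(H_N-NE)\Psi_N\rangle<\infty,\qquad \gamma^{(1)}_{\Psi_N}\rightharpoonup Z\,|u\rangle\langle u| .
\end{equation}
Then $\Psi_N(t)=e^{-iN^2tH_N}\Psi_N$ satisfies, for all $t\in\R$ and $k\ge1$,
\[
\gamma^{(k)}_{\Psi_N(t)}\rightharpoonup Z^k\,|u_t\rangle\langle u_t|^{\otimes k},\qquad \int\Big|\gamma^{(1)}_{\Psi_N(t)}(x,x)-|u_t(x)|^2\Big|\,dx\to0 .
\]
\end{theorem}

The energy condition allows an energy $O(N^{-2})$ per particle, which is the kinetic energy at wavelength $N$. The hypotheses can be met for every $u$.

\begin{proposition}\label{prop:initial}
For every normalized $u\in H^1(\R^3)$ there are normalized symmetric states $\Psi_N$ that satisfy \eqref{eq:hyp}.
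\end{proposition}

\begin{remark}
The whole particle density follows $|u_t|^2$, although only the fraction $Z$ of the bare particles is condensed. The missing weight is carried by the recoil momenta inside the clouds. The dressed particles are completely condensed: the proof shows that $\Psi_N(t)$ is close in norm to a polaron with envelope $N^{-3/2}u_t(\cdot/N)$, times a state of the remaining system. See \eqref{eq:norm}.
\end{remark}

\begin{remark}
The proof uses compactness and gives no rate of convergence. It does not describe the fluctuations around the condensate. We use both the hard core and the positive meson mass.
\end{remark}

\subsection{Comparison with the literature}

Effective equations for the renormalized Nelson dynamics are known in the mean-field regime \cite{AF,FLLM}, and for a fixed number of particles in weak coupling \cite{CM} and partially classical \cite{BM} limits. In all of these the bare mass appears. Dressed particles with a corrected mass occur in the adiabatic theory of Teufel \cite{Teu}, which treats a fixed number of particles and has an ultraviolet cutoff. We know of no earlier derivation of a nonlinear effective equation for a particle--field model in which $N\to\infty$ at fixed coupling.

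For pair potentials, the time-dependent Gross--Pitaevskii equation was derived by Erd\H os, Schlein and Yau \cite{ESY}. Other proofs, with rates of convergence, are given in \cite{Pic,BOS,BS,BK}, and three-body potentials are treated in \cite{TV}. All these proofs start from a non-negative interaction between structureless particles. Here the interaction has an attractive, retarded many-body part, and the condensing objects are composite.

Absence of binding for strong Coulomb repulsion was proved for $N$ Fr\"ohlich polarons by Frank, Lieb, Seiringer and Thomas \cite{FLST}, and for two particles in the massless Nelson model by Bley \cite{Bley}. Proposition~\ref{prop:S} is a short-range counterpart.

Our tools include the splitting of Fock space of Derezi\'nski and G\'erard \cite{DG}, see also \cite{GLL}, and Dyson's lemma \cite{Dys}. We use Polzer's concavity argument for the mass shell \cite{Pol1,Pol2}. From \cite{ESY} we take the idea of cutting off the energy of the initial state and passing to a limiting hierarchy. Uniqueness for that hierarchy is used in the form proved by Chen, Hainzl, Pavlovi\'c and Seiringer \cite{CHPS}.

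\subsection{Outline of the proofs}

\textbf{Energy estimates.} We give each particle the mesons in a ball whose radius is a fraction of the distance to its nearest neighbor. This bounds $H_N-NE$ from below by a sum of one-polaron excitation energies, up to exponentially decaying pair terms (Proposition~\ref{prop:coerc}). Moreover, the total excitation energy $O(1/N)$ is below the meson mass. Hence there are essentially no mesons far from the particles (Lemma~\ref{lem:loc}).

\medskip
\noindent\textbf{Dressed annihilation operators.} We study the operator that removes one particle together with its cloud, provided that no other particle is within a distance $R=(\log N)^2$. Its commutator with the Hamiltonian consists of the dispersion $\kappa P^2$ and a flux through the spheres of radius $\sim R$ around the other particles. Green's identity with the scattering solution $\fs$ shows that each sphere contributes $8\pi\kappa\fa$. The outcome is an operator version of \eqref{eq:GP} on low-energy states (Proposition~\ref{prop:comm}). The removed particle is tested against a spread-out wave packet. Triple collisions are therefore negligible, and no three-body problem has to be solved.

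\medskip
\noindent\textbf{Passage to the limit.} On low-energy states the bare annihilation operator is asymptotically $\sqrt Z$ times the dressed one. This leads to the Gross--Pitaevskii hierarchy for the bare reduced densities.

Section~\ref{sec:GP} deduces Theorem~\ref{thm:main} from these estimates. Section~\ref{sec:two} treats the two-polaron problem, and Section~\ref{sec:est} contains the proofs of the two main estimates.

\section{Preliminaries}

\subsection{Notation}

For Fock space valued functions of $X$, the symbols $|\Psi|$ and $(\Psi',\Psi)$ denote the pointwise norm and inner product. The integrated ones are $\|\Psi\|$ and $\langle\Psi',\Psi\rangle$, and $\langle A\rangle=\langle\Psi,A\Psi\rangle$. We set
\[
\|\Psi\|_+^2=\|\Psi\|^2+\sum_k\|\nabla_k\Psi\|^2+\|H_f^{1/2}\Psi\|^2 .
\]
The constants $c,C$, and those in $\lesssim$, do not depend on $N$ or on the length $R$ used below. We write $[s]_0^1=\min\{1,\max\{0,s\}\}$ and $\theta_R(x)=\theta(|x|/R)$. Here $\theta$ is smooth and nondecreasing, with $\theta=0$ below $1$ and $\theta=1$ above $2$.

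Let $\delta_X(y)=\min_k|y-x_k|$. On $\mathcal D_N$ the hard core gives
\begin{equation}\label{eq:pack}
\sum_ke^{-s|y-x_k|}\le C_se^{-s\delta_X(y)/2},\qquad \sum_{j\ne k}e^{-s|x_j-x_k|}\le C_se^{-sd_k/2}.
\end{equation}

By \cite[Thm.~7.12]{LL}, $\langle h,\omega h\rangle=\|h\|^2+\frac12\iint|h(y)-h(y')|^2\nu(y-y')$, where $0\le\nu(z)\lesssim|z|^{-4}e^{-3|z|/4}$. For a bounded real Lipschitz function $\chi$ it follows that
\begin{equation}\label{eq:omegaIMS}
\big|\langle\chi h,\omega\chi h\rangle-\Re\langle\chi^2h,\omega h\rangle\big|\le\frac12\iint|h(y)|^2\big(\chi(y)-\chi(y+z)\big)^2\nu(z)\,dz\,dy .
\end{equation}
Such $\chi$ are bounded multipliers on $H^s$ for $|s|\le1$.

\subsection{Splitting of Fock space}

A Lipschitz function $\vartheta(y,X)\in[0,\pi/2]$ defines an isometry $Jh=(h\sin\vartheta,h\cos\vartheta)$, and hence an isometry $I=\Gamma(J):\cF\to\cF\otimes\cF$. We call $I$ the splitting with angle $\vartheta$. If $\partial$ is a derivative in $X$, then $J^*\partial J=0$, and
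\begin{equation}\label{eq:split}
\begin{gathered}
(a(h)\otimes1)I=Ia(h\sin\vartheta),\qquad I^*(\dG(T)\otimes1)I=\dG(\sin\vartheta\,T\sin\vartheta),\\
Ia^*(h)=\big(a^*(h\sin\vartheta)\otimes1+1\otimes a^*(h\cos\vartheta)\big)I,\\
I^*\partial I=0,\qquad(\partial I)^*\partial I=\dG(|\partial\vartheta|^2).
\end{gathered}
\end{equation}
The first line holds for the second factor with $\cos\vartheta$ in place of $\sin\vartheta$. Both $I$ and $I^*$ are bounded for the norms $\|\cdot\|_+$.

\subsection{The dressed Hamiltonian}

The function $B^\infty=-g(\omega-\Delta)^{-1}v$ is real and radial, and lies in $H^s$ for $s<1$ but not in $H^1$. Away from the origin it is smooth, with exponentially decaying derivatives. We multiply it by a smooth radial cutoff that equals one near the origin. This gives a function $B$ supported in $|y|\le r_B\le\min\{1,r_0/8\}$, and
\[
\eta_B:=\|\omega^{-1/4}\nabla B\|\to0\qquad\text{as }r_B\to0.
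\]
We fix $r_B$ small, depending only on $g$ and $r_0$.

Let $W(h)=e^{a^*(h)-a(h)}$, $\mathcal U_N=\prod_kW(B_{x_k})$ and $\beta_k=\nabla_{x_k}B_{x_k}$. We work with
\[
L_N=\mathcal U_N^*(H_N-NE)\,\mathcal U_N .
\]
Its form domain consists of the vectors with $\|\Psi\|_+<\infty$ that vanish outside $\mathcal D_N$. Its form is
\begin{align}
q_N(\Psi)&=\sum_k\Big(\|\nabla_k\Psi\|^2+Y_k[\beta_k]+\langle\phi(\tilde v_{x_k})+e_0\rangle\Big)+\Big\langle H_f+\sum_{j<k}\tilde V(x_j-x_k)\Big\rangle,\label{eq:form}\\
Y_k[\beta]&=-4\Re\langle a(\beta)\Psi,\nabla_k\Psi\rangle+2\|a(\beta)\Psi\|^2-2\Re\langle a(\beta)^2\rangle .\notag
\end{align}
Here $e_0$ is a constant. The functions $\tilde v=(\omega-\Delta)(B-B^\infty)$ and $\tilde V(x)=V(x)+2\langle B,\omega B_x\rangle+4g\langle v,B_x\rangle$, the latter for $|x|\ge r_0$, are bounded and decay exponentially. For $B^\infty$ in place of $B$, formula \eqref{eq:form} is Nelson's representation \cite{Nel,GW}; see \cite[Lem.~3.1]{FLLM}. It carries over to $B$ because $B-B^\infty$ is a Schwartz function. All kernels are real, so $L_N$ commutes with complex conjugation.

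We use Nelson's inequality \cite{Nel,GW},
\begin{equation}\label{eq:nelson}
|a(h)\Xi|^2+|(\Xi,a(h)^2\Xi)|\lesssim\|\omega^{-1/4}h\|^2\,(\Xi,(H_f+1)\Xi).
\end{equation}
Fix a Lipschitz cutoff $\lambda$, the sine of an angle, which equals $1$ for $|y|\le r_0/8$ and $0$ for $|y|\ge r_0/4$. Put $\lambda_k=\lambda_{x_k}$. Suppose that $h$ is supported in $|y-x_k|\le r_B$. Applying \eqref{eq:nelson} in the first factor of the corresponding splitting shows that $H_f$ may be replaced by $\dG(\lambda_k\omega\lambda_k)$. The $\lambda_k$ have disjoint supports, so $\sum_k\lambda_k\omega\lambda_k\lesssim\omega$. By \eqref{eq:pack}, $\|\sum_k\tilde v_{x_k}\|^2\lesssim N$. For small $r_B$ we conclude that
\begin{equation}\label{eq:crude}
\tfrac12\|\Psi\|_+^2-CN\|\Psi\|^2\le q_N(\Psi)\le C\|\Psi\|_+^2+CN\|\Psi\|^2 .
\end{equation}

Define
\[
D_k=\nabla_k-2a(\beta_k),\qquad j_k(\Psi',\Psi)=(D_k\Psi',\Psi)-(\Psi',D_k\Psi).
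\]
For bounded real Lipschitz functions $h(X)$ the product rule gives
\begin{gather}
q_N(\Psi',h\Psi)-q_N(h\Psi',\Psi)=\sum_k\int\nabla_kh\cdot j_k(\Psi',\Psi),\label{eq:green}\\
q_N(h\Psi)=\Re q_N(h^2\Psi,\Psi)+\sum_k\|(\nabla_kh)\Psi\|^2.\label{eq:IMS}
\end{gather}
Suppose that $\sin\vartheta=1$ (or $\cos\vartheta=1$) on the support of $\beta_k$, and let $a(\beta_k)$ act on the first (or second) factor. Then \eqref{eq:split} shows that the current is exactly preserved:
\begin{equation}\label{eq:current}
j_k(I\Psi',I\Psi)=j_k(\Psi',\Psi).
\end{equation}

\subsection{Localization of the field}

We call $\Psi$ \emph{$s$-localized} if its Fock components vanish whenever some meson coordinate satisfies $\delta_X(y)>s$. The contraction $T_s=\Gamma(\cos(\frac\pi2[\delta_X-s+1]_0^1))$ produces such vectors. On localized vectors, the Hamiltonian decouples between distant clusters. Let $q^{\ext}$ be the form of $L_m\otimes1+1\otimes L_{N-m}$.

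\begin{lemma}\label{lem:split}
Let $R$ be large, and let $\vartheta$ have a bounded Lipschitz constant in $y$ and in each $x_k$. Suppose that, for $X$ in an open set $\mathcal O$, we have $\sin\vartheta=1$ within distance $R/6$ of $x_1,\dots,x_m$, and $\cos\vartheta=1$ within distance $R/6$ of the other particles. If $\Psi$ is $R/8$-localized and $\Theta$ vanishes outside $\mathcal O$, then
\[
|q_N(\Psi,I^*\Theta)-q^{\ext}(I\Psi,\Theta)|\lesssim N^2e^{-cR}\|\Psi\|_+\|\Theta\|_+ .
\]
\end{lemma}

\begin{proof}
On $\mathcal O$, the operator $\partial I$ annihilates the localized vectors $\Psi$, $\nabla_k\Psi$ and $a(\beta_k)\Psi$. Moreover, $I$ intertwines $a(\beta_k)$ and $a^*(\beta_k)$ by \eqref{eq:split}. So the kinetic terms and the $Y_k$ agree exactly.

The terms $\phi(\tilde v_{x_k})$ differ by tails of $\tilde v$ at distance at least $R/6$. The pair terms differ by values of $\tilde V$ at distance at least $R/3$. The field energies differ by a sum, over the mesons of $\Psi$, of the operator $(\omega\oplus\omega)J-J\omega$ restricted to $\{\delta_X\le R/8\}$. Its kernel is $\pm(J(y)-J(y'))\nu(y-y')$ and vanishes for $|y-y'|<R/24$. Its norm is therefore $O(e^{-cR})$.
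\end{proof}

\begin{lemma}\label{lem:loc}
There is $\alpha>0$ with the following property. If $L_N\ge0$, then all normalized $\Psi\in\operatorname{Ran}\id(L_N\le\frac14)$ satisfy, for $s\ge r_0+2$,
\[
\langle\dG(e^{2\alpha\delta_X})\rangle\lesssim N,\qquad\|\Psi-T_s\Psi\|_+\lesssim Ne^{-\alpha s}.
\]
\end{lemma}

\begin{proof}
Let $\zeta(y,X)=\exp\big(\alpha(\min\{\delta_X(y),s'\}-r_0/4)_+\big)-1$ with $s'<\infty$. Regard $a\Psi$ as the function $y\mapsto a(y)\Psi$, and put
\[
Q(\Theta)=\int q_N(\Theta(y))\,dy+\langle\Theta,\omega_y\Theta\rangle\ \ge\ \|\Theta\|^2 .
\]
Since $\zeta$ vanishes on the supports of the $\beta_k$, the commutation relations give
\[
\langle\zeta a\Psi,\zeta aL_N\Psi\rangle=Q(\zeta^2a\Psi,a\Psi)+\Big\langle\zeta a\Psi,\zeta\sum_k\tilde v_{x_k}\Psi\Big\rangle .
\]
We take the real part and apply \eqref{eq:IMS} and \eqref{eq:omegaIMS}. Both localization errors are at most $C\alpha^2\|(\zeta+1)a\Psi\|^2$. For small $\alpha$, \eqref{eq:pack} gives $\|\zeta\sum_k\tilde v_{x_k}\|_{L^2_y}^2\lesssim N$. Also $\langle\cN\rangle\lesssim N$ by \eqref{eq:crude}. With $M=\|\zeta a\,\id(L_N\le\frac14)\|<\infty$ we obtain
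\begin{equation}\label{eq:agmon}
Q(\zeta a\Psi)\le(\tfrac14+C\alpha^2)M^2+C\sqrt NM+CN .
\end{equation}
To justify the computation, insert a smooth cutoff $\chi(\cN/l)$. The terms of $q_N$ change $\cN$ by at most two. The cutoff thus produces a double commutator of size $O(l^{-1})\|\Psi\|_+^2$ at fixed $s'$ and $N$, and we let $l\to\infty$.

Taking the supremum over $\Psi$ in \eqref{eq:agmon} gives $M^2\lesssim N$, and then $Q(\zeta a\Psi)\lesssim N$, uniformly in $s'$. This proves the first bound. By \eqref{eq:crude}, we also have $\|\zeta a\Psi\|_+^2+\|\omega_y^{1/2}\zeta a\Psi\|^2\lesssim N^2$.

Now let $s'>s$. The operator $T_s$ multiplies by $G=\prod_i\chi(y_i)$, with the cutoff $\chi$ from its definition, and
\[
(1-G)^2+|\nabla_XG|^2\lesssim e^{-2\alpha s}\sum_i\zeta(y_i)^2 .
\]
This controls $(1-G)\Psi$ and its $X$-gradient. For the energy of the $i$th meson write $1-G=(1-\chi(y_i))G_i+(1-G_i)$, where $G_i$ omits the $i$th factor. In the first term, $(1-\chi)/\zeta$ is a Lipschitz multiplier of size $O(e^{-\alpha s})$. In the second, $1-G_i$ commutes with $\omega_{y_i}$ and obeys the same bound as $1-G$.
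\end{proof}

\subsection{The polaron}

Let $P_f$ be the field momentum and $\tau_x=e^{-ix\cdot P_f}$. The fibers of $L_1$ are $L(P)=W(B)^*(H(P)-E)W(B)$. They form an analytic family with form domain $D(P_f)\cap D(H_f^{1/2})$ \cite{Can}, whose norm we also write as $\|\cdot\|_+$.

\begin{lemma}\label{lem:polaron}
\textup{(i)} We have $E(P)-E\gtrsim\min\{P^2,1\}$, and \eqref{eq:kappaZ} holds. Zero is a simple isolated eigenvalue of $L(0)$. Its normalized eigenvector $\psi$ can be chosen real and rotation invariant, with $(\Omega,W(B)\psi)=\sqrt Z$.

\textup{(ii)} We have $(\psi,\dG(e^{2\alpha|y|})\psi)<\infty$. For large $s$, the vector $\psi^s=T_s\psi/|T_s\psi|$ satisfies $\|\psi^s-\psi\|_++|\partial_s\psi^s|\lesssim e^{-cs}$.

\textup{(iii)} Write $\psi_x=\tau_x\psi$, and decompose $\Xi(x)=w(x)\psi_x+\Xi^\perp(x)$ with $w=(\psi_x,\Xi)$. Then
\[
q_1(\Xi)\gtrsim\|\nabla w\|^2+\|\Xi^\perp\|_+^2 .
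\]
\end{lemma}

\begin{proof}
For every $P$, the semigroup of $H(P)$ improves positivity with respect to a self-dual cone that contains $\Omega$ \cite{Miy,Lam}. Hence $E(P)=-\lim_{T\to\infty}T^{-1}\log(\Omega,e^{-TH(P)}\Omega)$. Moreover a ground state, if there is one, is unique and not orthogonal to $\Omega$.

We now argue as in \cite{Pol1,Pol2}. A Gaussian ultraviolet cutoff leads to the same renormalized operator, since the dressed forms converge by \eqref{eq:nelson}. With this cutoff, the Feynman--Kac formula expresses $(\Omega,e^{-TH(P)}\Omega)$ as a positive constant times
\[
\mathbb E\Big[e^{iP\cdot X_T}\exp\iint_{[0,T]^2}\mathsf w(X_t-X_s,t-s)\,ds\,dt\Big],
\]
where $X_t$ is a Brownian motion. The spatial Fourier transform of $\mathsf w$ is a positive multiple of $e^{-k^2/\Lambda^2}e^{-|t|\omega}/\omega$, which is completely monotone in $k^2$. So $\mathsf w(\cdot,t)$ is a positive mixture of centered Gaussians. Expanding the exponential shows that the expectation is a positive mixture of functions $e^{-sP^2}$. It is therefore nonincreasing and log-convex in $P^2$. Letting $\Lambda\to\infty$ and $T\to\infty$, we find that $E(P)$ is a nondecreasing concave function of $P^2$. It tends to infinity, by \eqref{eq:crude} and $H_f\ge|P_f|$. This gives $E(0)=E$ and the lower bound in (i).

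Lemma~\ref{lem:loc} applies with $N=1$, and its bounds hold in almost every fiber. A subset of $\cF$ on which $H_f+1$ and $\dG(e^{2\alpha|y|})$ have bounded expectation is precompact. Hence the spectrum of $L(P)$ below $1/4$ is discrete for almost every $P$, and by norm resolvent continuity for every $P$. Analytic perturbation theory now gives an eigenvector $\psi(P)$ for small $P$, with $\psi(0)=\psi$, and the expansion of $E(P)$. Part (ii) follows from Lemma~\ref{lem:loc} by letting $P\to0$. Uniqueness and the nonzero vacuum overlap give the symmetries of $\psi$. If $Z$ were $1$, then $\psi=W(-B)\Omega$, which is not in $D(P_f)$ because $B\notin H^1$.

The form of $L(P)$ equals that of $L(0)$ plus $P^2$ plus a term linear in $P$. The linear term vanishes on $\psi$, because $\psi$ is real. This gives $\kappa\le1$. Together with the gap it also gives
\[
(\Xi,L(P)\Xi)\ge c\|\Xi^\perp\|_+^2-CP^2|\Xi|^2 .
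\]
For $|P|\le1$ we combine this with $L(P)\ge cP^2$ and obtain (iii) in that fiber. For $|P|\ge1$, part (i) and \eqref{eq:crude} give $L(P)\gtrsim(P-P_f)^2+H_f+1$. It then remains to note that $|P||(\psi,\Xi)|\le|(P-P_f)\Xi|+C|\Xi|$.
\end{proof}

\section{The Gross--Pitaevskii approximation}\label{sec:GP}

\subsection{Cells and the energy bound}

For $\ell\ge1$ and $R\in[1,\infty]$, put $\rho_k=\frac14\min\{d_k,R\}$. The \emph{cells} $\{|y-x_k|<\rho_k\}$ are disjoint. Let $I_k$ be the splitting with angle
\[
\vartheta_k(y)=\tfrac\pi2\big[(\rho_k-|y-x_k|)/\ell\big]_0^1 .
\]
Projecting the first factor onto $\psi_{x_k}$, we write $I_k\Psi=\psi_{x_k}\otimes w_k+\Psi_k^\perp$. Define
\[
e_k=|\nabla_kw_k|^2+|\nabla_k\Psi_k^\perp|^2+|((H_f+1)^{1/2}\otimes1)\Psi_k^\perp|^2+\id(\rho_k\le2\ell)\,|D_k\Psi|^2 .
\]

\begin{proposition}\label{prop:coerc}
There are $\ell,c,C>0$ such that, for all $N\ge2$, $R\in[1,\infty]$ and $\Psi$,
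\[
q_N(\Psi)+C\sum_k\langle e^{-c\rho_k}\rangle\ge c\sum_k\int e_k .
\]
\end{proposition}

The proof is given in Section~\ref{sec:coerc} and does not use \eqref{eq:S}. We fix this $\ell$. Under \eqref{eq:S} it follows that
\begin{equation}\label{eq:coerc}
\sum_k\int\big(e_k+d_k^{-4}|\Psi|^2\big)\lesssim q_N(\Psi)+Ne^{-cR}\|\Psi\|^2 .
\end{equation}
The definition of $e_k$ gives the pointwise bounds
\begin{equation}\label{eq:pointwise}
\big|\nabla_k|\Psi|\big|^2\le e_k,\qquad|D_kI_k\Psi-(D_k\psi_{x_k})\otimes w_k|^2\lesssim e_k,\qquad|D_k\Psi|^2\lesssim e_k+|\Psi|^2 .
\end{equation}
For the last one, note that $D_k\Psi=I_k^*D_kI_k\Psi$ where $\rho_k>2\ell$. Since $\psi$ is real, $j_k(\psi_{x_k},\psi_{x_k})=0$.

For a pair of particles we write
\[
r=x_1-x_2,\quad D=D_1-D_2,\quad j=j_1-j_2,\quad\psi_{12}=\psi_{x_1}\otimes\psi_{x_2}.
\]
Let $R$ be large and finite. Where $d_1,d_2>R$, the map $\cI=(1\otimes I_2)I_1$ splits the field into three factors. It does not depend on the order in which the two cells are split off. Let $w_{12}$ be the component of $\cI\Psi$ along $\psi_{12}$. Applying \eqref{eq:pointwise} in both orders gives
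\begin{equation}\label{eq:pair}
|\cI\Psi-\psi_{12}\otimes w_{12}|^2+|D\cI\Psi-(D\psi_{12})\otimes w_{12}|^2\lesssim e_1+e_2 .
\end{equation}

\subsection{Dressed annihilation operators}\label{sec:ops}

In the rest of this section, and in Section~\ref{sec:comm}, we assume \eqref{eq:S} and take
\[
R=(\log N)^2 .
\]
Then $e^{-cR}=O(N^{-\infty})$. We write $\tO(N^{-s})$ for $O(N^{-s}R^C)$. We consider symmetric states of $n$ particles, with $N-n\ge0$ fixed as $N\to\infty$. We set $P_K=\id(L_n\le K/N)$, and constants may depend on $K$.

If $\Psi$ is normalized and $q_n(\Psi)\le K/N$, then \eqref{eq:coerc}, \eqref{eq:pointwise} and symmetry give, for each fixed $C_1$,
\begin{equation}\label{eq:apriori}
\int e_k\lesssim N^{-2},\qquad\int_{d_k\le C_1R}\big(|\Psi|^2+|D_k\Psi|^2\big)=\tO(N^{-2}).
\end{equation}

Let $f_N=N^{-3/2}f(\cdot/N)$ and $\tilde w_\Psi(x)=N^{3/2}w_1(Nx,\cdot)$. The latter is a function with values in the $(n-1)$-particle space, and \eqref{eq:apriori} bounds it in $H^1$. The dressed and the bare annihilation operator are
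\[
\fb(f)\Psi=\int\bar f(x)\,\tilde w_\Psi(x)\,dx,\qquad\fb_0(f)\Psi=\int\bar f_N(x)\,W(B_x)\Psi(x,\cdot)\,dx .
\]
Both have norm at most $\|f\|_{L^2}$. The $\fb_0(f)$ commute with each other, and for $n=N$
\begin{equation}\label{eq:gamma}
\big\langle\fb_0(g_k)\cdots\fb_0(g_1)\Psi,\fb_0(f_k)\cdots\fb_0(f_1)\Psi\big\rangle=\big\langle\otimes_if_i,\gamma^{(k)}_{\mathcal U_N\Psi}\otimes_ig_i\big\rangle .
\end{equation}

\begin{lemma}\label{lem:bare}
For $f\in L^2(\R^3)$ we have $\|(\fb_0(f)-\sqrt Z\,\fb(f))P_K\|\to0$.
\end{lemma}

\begin{proof}
We may assume that $f$ is bounded. By Lemma~\ref{lem:loc} and \eqref{eq:apriori}, we may replace a normalized $\Psi\in\operatorname{Ran}P_K$ by $\id(d_1>R)T_{R/8}\Psi$. Put $\Xi(x)=W(B_x)\Psi(x,\cdot)$, and let $\Pi_x$ project onto the states with no meson within distance $R/8$ of $x$.

On the present vectors, $I_1$ simply sorts the mesons into those near $x_1$ and the others. So $\Pi_x\Xi(x)$ is the component of $(W(B_x)\otimes1)I_1\Psi$ with $\Omega$ in the first factor. It equals $\sqrt Z\,w_1+o(1)$ in norm.

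The vectors $(1-\Pi_x)\Xi(x)$ and $(1-\Pi_{x'})\Xi(x')$ are orthogonal for $|x-x'|>R/4$. Indeed, the first has a meson near $x$ and the second has none there. Hence
\[
\Big\|\int\bar f_N(x)(1-\Pi_x)\Xi(x)\,dx\Big\|^2\lesssim R^3\|f_N\|_\infty^2\to0.\qedhere
\]
\end{proof}

Let $\hat\rho(h)=N^{-1}\sum_kh(x_k/N)$. Fix a smooth radial probability density $m$ supported in the unit ball, and put $m_s=s^{-3}m(\cdot/s)$. The regularized nonlinearity is
\[
\mathfrak n_\varepsilon(f)\Psi=\int\bar f(x)\,\hat\rho\big(m_\varepsilon(x-\cdot)\big)\,\tilde w_\Psi(x)\,dx .
\]
The next statement is the core of the paper. It is proved in Section~\ref{sec:comm}.

\begin{proposition}\label{prop:comm}
For $f\in C_c^\infty(\R^3)$ there are uniformly bounded operators $\fb_*(f)$ with the following properties, for every $K$. First, $\|(\fb_*(f)-\fb(f))P_K\|\to0$. Second, $q_{n-1}(\fb_*(f)P_K\Psi)\lesssim N^{-1}\|\Psi\|^2$. Third, for all $\varepsilon\in(0,1]$,
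\[
\limsup_{N\to\infty}\Big\|P_K\Big(N^2\big(\fb_*(f)L_n-L_{n-1}\fb_*(f)\big)-\fb(-\kappa\Delta f)-8\pi\kappa\fa\,\mathfrak n_\varepsilon(f)\Big)P_K\Big\|\lesssim\sqrt\varepsilon .
\]
\end{proposition}

Let $\cL_K$ be the class of bounded sequences $\Psi_N$, with $N-n$ fixed, such that $\|(1-P_{K'})\Psi_N\|\to0$ for every $K'>K$.

\begin{lemma}\label{lem:class}
For $f,h\in C_c^\infty(\R^3)$ with $h$ real, the operators $\fb_*(f)$, $\fb(f)$, $\fb_0(f)$ and $\hat\rho(h)$ preserve $\cL_K$. For $\fb$ and $\fb_0$ this extends to $f\in L^2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:bare} and density, it suffices to treat $T=\fb_*(f)$ and $T=\hat\rho(h)$. For every $K'$, both satisfy
\begin{equation}\label{eq:T}
\|P_{K'}(TL-LT)P_{K'}\|\lesssim N^{-2},\qquad q(TP_{K'}\Psi)\lesssim N^{-1}\|\Psi\|^2 .
\end{equation}
For $\fb_*(f)$ this is Proposition~\ref{prop:comm} with $\varepsilon=1$. For $\hat\rho(h)$ we have $|\nabla_k\hat\rho(h)|\lesssim N^{-2}$, so the second bound follows from \eqref{eq:IMS}. The first follows from \eqref{eq:green}, once we know that $\int|j_k(\Psi',\Psi)|\lesssim N^{-1}$ for normalized $\Psi,\Psi'\in\operatorname{Ran}P_{K'}$. On $\{d_k\le R\}$ this is a consequence of \eqref{eq:apriori}. On $\{d_k>R\}$ we use \eqref{eq:current} and \eqref{eq:pointwise}. The leading term vanishes, and each remaining term contains a factor $e_k^{1/2}$.

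Let $K<K_1<K_2<K_3$ and $A=(P_{K_3}-P_{K_2})TP_{K_1}$. The spectral subspaces on the two sides of $A$ are separated by $(K_2-K_1)/N$. Therefore
\[
\|A\|=\Big\|\int_0^\infty e^{-sL}(LA-AL)e^{sL}\,ds\Big\|\le\frac{N\|LA-AL\|}{K_2-K_1}\to0 .
\]
The second bound in \eqref{eq:T} gives $\|(1-P_{K_3})TP_{K_1}\|\le C(K_1)K_3^{-1/2}$. We conclude by letting $K_3\to\infty$.
\end{proof}

\subsection{The limiting hierarchy}

We use two known results.

The weak quantum de Finetti theorem \cite{AN,LNR} concerns bosonic states whose marginals have weak-$*$ limits $\gamma^{(k)}$. It states that there is a unique phase invariant probability measure $\mu$ on the unit ball of $L^2$ with $\gamma^{(k)}=\int|z\rangle\langle z|^{\otimes k}d\mu(z)$ for all $k$.

The second result is the uniqueness theorem of \cite{CHPS}. Let such limits $\gamma^{(k)}(t)$ form a mild solution of the cubic Gross--Pitaevskii hierarchy on $\R^3$, with either sign of the coupling, and let their measures $\mu_t$ be supported in a fixed ball of $H^1$. Then $\mu_t$ is the image of $\mu_0$ under the flow of the corresponding cubic Schr\"odinger equation, as long as that flow exists on the ball.

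\begin{proposition}\label{prop:hier}
Let $\Psi_N\in\operatorname{Ran}\id(L_N\le K/N)$ be normalized and symmetric, and let $\Psi_N(t)=e^{-iN^2tL_N}\Psi_N$. Every subsequence has a further subsequence along which the marginals of $\mathcal U_N\Psi_N(t)$ converge for all $t$. Their measures $\mu_t$ are supported in $\{\|z\|_{L^2}^2\le Z\}$. For $\mu_0$-almost every initial value, the equation
\begin{equation}\label{eq:GPZ}
i\partial_tz=-\kappa\Delta z+8\pi\kappa\fa Z^{-1}|z|^2z
\end{equation}
has a global $H^1$ solution, and $\mu_t$ is the image of $\mu_0$ under this flow.
\end{proposition}

\begin{proof}
Put $P=P_{K+1}$ and $\hat\fb(f)=P\fb_*(f)P$. For $f_i,g_i\in C_c^\infty$ consider
\[
G_N(t)=\big\langle\hat\fb(g_k)\cdots\hat\fb(g_1)\Psi_N(t),\hat\fb(f_k)\cdots\hat\fb(f_1)\Psi_N(t)\big\rangle .
\]
By Lemma~\ref{lem:class}, all vectors that occur here and below belong to $\cL_K$. On this class, $P$ is asymptotically the identity, and $\fb_*$, $\fb$ and $Z^{-1/2}\fb_0$ asymptotically agree. So $Z^kG_N(t)$ differs from \eqref{eq:gamma} by $o(1)$.

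The derivative $i\dot G_N$ is a signed sum of $2k$ terms. In each of them one factor is replaced by $N^2P(\fb_*L-L\fb_*)P$. By Proposition~\ref{prop:comm}, $G_N$ is uniformly Lipschitz. The Arzel\`a--Ascoli theorem gives the subsequence and the measures $\mu_t$.

Let $(h_i)$ be a finite orthonormal family of Schwartz functions, and let $\Psi'\in\cL_K$. By \eqref{eq:apriori} there is $M=M(K)$ such that
\[
\sum_i\|\fb(h_i)\Psi'\|^2\le\|\Psi'\|^2,\qquad\sum_i\|\fb(\sqrt{1-\Delta}\,h_i)\Psi'\|^2\le M\|\Psi'\|^2+o(1).
\]
Iterating these bounds gives $\int\|z\|_{L^2}^{2k}d\mu_t\le Z^k$ and $\int\|z\|_{H^1}^{2k}d\mu_t\le(ZM)^k$ for all $k$. Hence $\mu_t$ is supported where $\|z\|_{L^2}^2\le Z$ and $\|z\|_{H^1}^2\le ZM$.

Next we identify the nonlinear terms. Approximate the kernel $f(x)m_\varepsilon(x-x')$ by finite sums of products of test functions, in the norm $\sup_{x'}\|\cdot\|_{L^2_x}$. This approximates $\mathfrak n_\varepsilon(f)$ in operator norm, uniformly in $N$, by finite sums of operators $\hat\rho(h)\fb(f')$. Since $\hat\rho(h)$ commutes with $\fb_0$ up to $O(1/N)$, it may be moved to the center of the inner product. For $\Psi',\Psi''\in\cL_K$, symmetry and \eqref{eq:apriori} give
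\[
\langle\Psi'',\hat\rho(h)\Psi'\rangle=\langle\tilde w_{\Psi''},h\,\tilde w_{\Psi'}\rangle+o(1).
\]
The operator $h(1-\Delta)^{-1/2}$ is compact. So the right side is approximated, uniformly in $N$, by finite sums $\sum_i\langle\fb(h_i)\Psi'',\fb(hh_i)\Psi'\rangle$, where $(h_i)$ is an orthonormal basis. In the limit, $\hat\rho(h)$ thus inserts the factor $Z^{-1}\langle z,hz\rangle$ under the integral $d\mu_t(z)$.

Let $p(z)=\prod_i\langle f_i,z\rangle\langle z,g_i\rangle$, with real differential $p'$. Dominated convergence now yields
\[
\int p\,d\mu_t-\int p\,d\mu_0=\int_0^t\!\!\int p'(z)\Big[i\kappa\Delta z-\frac{8\pi i\kappa\fa}{Z}(m_\varepsilon*|z|^2)z\Big]d\mu_s(z)\,ds+O(\sqrt\varepsilon).
\]
By the $H^1$ bound we may let $\varepsilon\to0$, and then extend the identity to $f_i,g_i\in H^1$. Choosing freely evolving test functions gives the mild form of the hierarchy for \eqref{eq:GPZ}. If $\fa=0$ it is linear and the claim is immediate. Otherwise we apply \cite{CHPS} on successive time intervals, whose length depends only on $M$.
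\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We replace $\Psi_N$ by $\mathcal U_N^*\Psi_N$ and fix $t$. It suffices to identify the limit along any subsequence for which the marginals at times $0$ and $t$ converge. Call the corresponding measures $\mu_0$ and $\mu_t$.

By \eqref{eq:hyp}, the normalized vectors $\Psi_N^K=P_K\Psi_N/\|P_K\Psi_N\|$ are within $CK^{-1/2}$ of $\Psi_N$, and this persists in time. Proposition~\ref{prop:hier} provides measures $\mu_s^K$ for them. We claim that
\begin{equation}\label{eq:TV}
\|\mu_s-\mu_s^K\|_{\rm TV}\le CK^{-1/2},\qquad s\in\{0,t\}.
\end{equation}
Indeed, the difference of the two states is a difference of two positive operators of trace $O(K^{-1/2})$. Along a subsequence, each of these has a de Finetti measure of that mass. The claim follows because the measure is determined linearly by the marginals.

In particular, $\mu_0$ is supported in $\{\|z\|^2\le Z\}$. Since $\int|z\rangle\langle z|\,d\mu_0=Z|u\rangle\langle u|$, it is the uniform measure on the circle $\{e^{i\varphi}\sqrt Zu\}$. For large $K$, the measure $\mu_0^K$ gives this circle a mass of at least $1-CK^{-1/2}>0$. Hence the solution $u_s$ of \eqref{eq:GP} is global, and $\mu_t^K$ gives at least the same mass to the circle through $\sqrt Zu_t$. Letting $K\to\infty$ in \eqref{eq:TV} shows that $\mu_t$ is the uniform measure on that circle. This proves the convergence of the marginals.

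By the same energy cutoff, Lemma~\ref{lem:bare} applies to $\Psi_N(t)$. It gives $\|\Phi_N\|\to1$ for $\Phi_N=\fb(u_t)\Psi_N(t)$. As $I_1$ is an isometry, we obtain
\begin{equation}\label{eq:norm}
\big\|I_1\Psi_N(t)-(u_t)_N(x_1)\,\psi_{x_1}\otimes\Phi_N\big\|\to0 .
\end{equation}
Both $I_1$ and $\mathcal U_N$ preserve pointwise norms, so the particle density converges in $L^1$.

So far we have not used the sign of $\fa$. By Proposition~\ref{prop:initial} and the argument above, \eqref{eq:GP} has a global solution for every normalized $u\in H^1$. If $\fa<0$, there are such $u$ with finite variance and negative energy, and these blow up \cite{Gla}. Hence $\fa\ge0$.

By \eqref{eq:pack}, the potential $V'=V-\delta e^{-|x|}$ still satisfies \eqref{eq:S} for small $\delta>0$. So its scattering length $\fa'$ is non-negative too. Inserting a minimizing sequence for $V$ into \eqref{eq:a} for $V'$ gives
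\[
0\le8\pi\kappa\fa'\le8\pi\kappa\fa-\delta\int e^{-|r|}|\fs|^2dr .
\]
The scattering solution $\fs$ is not zero, and thus $\fa>0$.\qed

\section{The two-polaron problem}\label{sec:two}

In this section we assume \eqref{eq:S}, and $R$ is a free large parameter.

\subsection{The scattering length}

Fix a large $r_1>r_0$. For configurations of any number of particles with $\min_kd_k\ge r_1$, let
\begin{equation}\label{eq:Lambda}
\Lambda(X)=\bigotimes_k\tau_{x_k}\psi^{d_k/40}\in\cF .
\end{equation}
The clouds occupy disjoint balls, and the product refers to the corresponding factorization of $\cF$. The vector $\Lambda(X)$ is real and normalized.

For $N=2$ we consider translation invariant functions, $\Xi(x_1+z,x_2+z)=\tau_z\Xi(x_1,x_2)$. Their norms and their form $q^0$ are defined by integrating over $r=x_1-x_2$ only. All previous inequalities hold for them. To see this, apply the inequalities to $h(x_2/l)\Xi$ with $h$ real, and let $l\to\infty$. Below, $T$ denotes translation invariant vectors in the form domain with compact support in $r$.

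The reference state is $S=\theta_{r_1}(r)\Lambda(x_1,x_2)$. Put $\mathcal G(T)=q^0(T,S)$. We claim that
\begin{equation}\label{eq:G}
|\mathcal G(T)|\lesssim\|e^{-c|r|}T\|_+ .
\end{equation}
By a partition of unity, we may assume that $T$ is supported in $R<|r|<2R$ with $R$ large. There $S$ is $R/8$-localized, and $I_1S=\psi_{12}+O(e^{-cR})$ in the local form norm, by Lemma~\ref{lem:polaron}(ii). Moreover, $\psi_{12}$ is a zero-energy solution for $L_1\otimes1+1\otimes L_1$. So \eqref{eq:G} follows from Lemma~\ref{lem:split} with $\Theta=I_1T$.

By \eqref{eq:G}, $\mathcal G$ extends to all vectors of polynomial growth. The energy of $S+T$ is then $\mathcal G(S)+2\Re\mathcal G(T)+q^0(T)$, and we define
\begin{equation}\label{eq:a}
8\pi\kappa\fa=\inf_T\big\{\mathcal G(S)+2\Re\mathcal G(T)+q^0(T)\big\}.
\end{equation}
The infimum does not change if $S$ is modified by an exponentially decaying vector.

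By \eqref{eq:coerc} with $R=\infty$, \eqref{eq:pointwise} and Hardy's inequality, $\|T/|r|\|^2\lesssim q^0(T)$. Apply \eqref{eq:IMS} with $h=r_0/(2|r|)$ and with $\sqrt{1-h^2}$. Since $q^0\ge0$, we get $q^0(hT)\lesssim q^0(T)$. With \eqref{eq:crude} this gives
\[
\big\|T/|r|\big\|_+^2\lesssim q^0(T).
\]
So $\mathcal G$ is bounded with respect to $q^0$, and the infimum in \eqref{eq:a} is attained in the completion. The minimizer is a function $\xi$ with $\|\xi/|r|\|_+<\infty$. The scattering solution $\fs=S+\xi$ satisfies
\begin{equation}\label{eq:s}
q^0(T,\fs)=0\quad\text{for all }T,\qquad8\pi\kappa\fa=\mathcal G(S)+\mathcal G(\xi)=\mathcal G(\fs).
\end{equation}
It is not zero, because $S/|r|$ is not square integrable.

\subsection{The flux through a large sphere}

On the shell $\Sigma_R=\{R<|r|<2R\}$, let $\Xi^\flat\in\cF\otimes\cF$ be the component of $\cI\Xi$ with the vacuum in the third factor. There $\cI S=S^\flat\otimes\Omega$. Moreover $S^\flat$ and $DS^\flat$ agree with $\psi_{12}$ and $D\psi_{12}$ up to $O(e^{-cR})$.

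\begin{lemma}\label{lem:flux}
Let $\sigma_R=-\nabla\theta_R\cdot j(\psi_{12},\xi^\flat)$. As $R\to\infty$,
\[
\|\xi^\flat\|_{L^2(\Sigma_R)}+\|D\xi^\flat\|_{L^2(\Sigma_R)}=o(R),\qquad\|\sigma_R\|_{L^2}=o(1/R),\qquad\int\sigma_R\to8\pi\kappa\fa .
\]
\end{lemma}

\begin{proof}
Let $\zeta=\theta_{R/2}(1-\theta_{2R})$, which equals one on $\Sigma_R$. Since $\xi/|r|\in L^2$, the $L^2$ norm of $\xi$ over the support of $\zeta$ is $o(R)$. By \eqref{eq:IMS}, \eqref{eq:s} and \eqref{eq:G},
\[
q^0(\zeta\xi)=-\Re\mathcal G(\zeta^2\xi)+2\|(\nabla\zeta)\xi\|^2\to0 .
\]
Hence \eqref{eq:coerc} shows that the densities $e_1,e_2$ of $\xi$ satisfy $\int_{\Sigma_R}(e_1+e_2)\to0$. The first two claims now follow from \eqref{eq:pair} and $j(\psi_{12},\psi_{12})=0$.

By \eqref{eq:current} we have $j(S^\flat,\xi^\flat)=j(S,\xi)$. This equals $j(S,\fs)$, since $S$ is real. Therefore \eqref{eq:green} and \eqref{eq:s} give
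\[
\int\sigma_R=q^0\big(S,(1-\theta_R)\fs\big)-q^0\big((1-\theta_R)S,\fs\big)+o(1)=\overline{\mathcal G((1-\theta_R)\fs)}+o(1).
\]
The right side tends to $8\pi\kappa\fa$.
\end{proof}

\section{Estimates for the Hamiltonian}\label{sec:est}

\subsection{The lower bound}\label{sec:coerc}

\begin{proof}[Proof of Proposition~\ref{prop:coerc}]
Let $\chi_k=\sin\vartheta_k$ and $\chi_0=\prod_k\cos\vartheta_k$. The cells are disjoint, so $\sum_{k=0}^N\chi_k^2=1$. Let $t_k=q_1(I_k\Psi)\ge0$, where $q_1$ acts on $x_k$ and on the first Fock factor. By Lemma~\ref{lem:polaron}(iii), the integral of the first three terms of $e_k$ is at most $C_*t_k$. Put
\[
\mathcal Z=\langle\dG(\chi_0\omega\chi_0)\rangle,\qquad\mathcal P=\sum_k\langle e^{-c\rho_k}\rangle,\qquad h=\sum_k(1-\chi_k)\tilde v_{x_k}.
\]
The identities \eqref{eq:split} give
\begin{multline}\label{eq:identity}
q_N(\Psi)-\sum_kt_k=\Big\langle\dG\Big(\omega-\sum_{k\ge1}\big(\chi_k\omega\chi_k+|\nabla_k\vartheta_k|^2\big)\Big)+\phi(h)+\sum_{j<k}\tilde V(x_j-x_k)\Big\rangle\\
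+\sum_k\big(Y_k[\beta_k]-Y_k[\chi_k\beta_k]\big).
\end{multline}
We track the dependence of the constants on $\ell$ and $r_B$.

\medskip
\noindent\textit{The regular terms.} Let $\mathsf s(y)=\max_k(\rho_k-|y-x_k|)_+$ be the depth of $y$ inside its cell. For a small $\alpha'>0$ put
\[
p(y)=\ell^{-2}e^{-\alpha'(\mathsf s(y)-\ell)_+}.
\]
The unit vector $(\chi_0,\dots,\chi_N)$ has Lipschitz constant $\pi/(2\ell)$ in $y$. It is constant within distance $\mathsf s(y)-\ell$ of $y$. Also $|\nabla_k\vartheta_k|\le2/\ell$, and this gradient is supported where $0<\mathsf s\le\ell$. By \eqref{eq:omegaIMS}, the argument of $\dG$ in \eqref{eq:identity} is thus at least $\chi_0\omega\chi_0-Cp$, with a universal constant $C$.

Next, $\phi(h)\ge-\dG(p)-\int h^2/p$. If $\chi_k(y)\ne1$, then $|y-x_k|\ge\rho_k-\ell$ and $\mathsf s(y)\le|y-x_k|+\ell$. For small $\alpha'$ this gives
\[
|h|\,p^{-1/2}\le C_\ell\sum_ke^{-c\rho_k}e^{-c|y-x_k|}.
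\]
By Cauchy--Schwarz and \eqref{eq:pack}, the expectation of $\int h^2/p$ is at most $C_\ell\mathcal P$. The pair terms are bounded by $C\mathcal P$.

To bound $\dG(p)$, write $p=\sum_{k=0}^N\chi_k^2p$. The term $k=0$ contributes at most $\ell^{-2}\mathcal Z$. In the $k$th cell, $p$ equals $p_k=\ell^{-2}\min\{1,e^{\alpha'(|y-x_k|-\rho_k+\ell)}\}$. So the $k$th term is the expectation of $\dG(p_k)\otimes1$ in $I_k\Psi=\psi_{x_k}\otimes w_k+\Psi_k^\perp$. By Lemma~\ref{lem:polaron}(ii), it is at most $C_\ell\langle e^{-\alpha'\rho_k}\rangle+2C_*\ell^{-2}t_k$.

Altogether, the first line on the right of \eqref{eq:identity} is at least
\begin{equation}\label{eq:regular}
(1-C\ell^{-2})\mathcal Z-CC_*\ell^{-2}\sum_kt_k-C_\ell\mathcal P .
\end{equation}

\medskip
\noindent\textit{The singular terms.} We have $\chi_k\beta_k=\beta_k$ unless $\rho_k\le2\ell$. Always $\|\omega^{-1/4}\chi_k\beta_k\|\le C\eta_B$. By the local form of \eqref{eq:nelson}, the last sum in \eqref{eq:identity} is bounded by $C\eta_B\mathcal Y$, where
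\[
\mathcal Y=\sum_k\int_{\rho_k\le2\ell}\Big(|\nabla_k\Psi|^2+\big(\Psi,(\dG(\lambda_k\omega\lambda_k)+1)\Psi\big)\Big).
\]
On the support of $\lambda_k$ we have $\chi_k^2+\chi_0^2=1$. Hence
\[
\lambda_k\omega\lambda_k\le C\big(\chi_k\omega\chi_k+\chi_0\lambda_k\omega\lambda_k\chi_0\big).
\]
The second terms add up to at most $C\chi_0\omega\chi_0$.

For the first term and the gradient, choose a quadratic partition of unity in the variable $\rho_k$. Let its first member equal one for $\rho_k\le2\ell$ and vanish for $\rho_k\ge2\ell+1$. We apply \eqref{eq:IMS} to $q_1(I_k\Psi)$, and use \eqref{eq:crude} for the first member and $q_1\ge0$ for the second. This gives
\[
\int_{\rho_k\le2\ell}\Big(|\nabla_k\Psi|^2+(\Psi,\dG(\chi_k\omega\chi_k)\Psi)\Big)\le2t_k+C_\ell\langle e^{-c\rho_k}\rangle .
\]
Thus $\mathcal Y\le C'(\sum_kt_k+\mathcal Z)+C_\ell\mathcal P$, where $C'$ depends only on $r_0$.

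We first choose $r_B$ so that $CC'\eta_B\le1/4$. This fixes $C_*$, and we then take $\ell$ large. By \eqref{eq:identity} and \eqref{eq:regular},
\[
q_N(\Psi)\ge\tfrac12\Big(\sum_kt_k+\mathcal Z\Big)-C\mathcal P .
\]
The last term of $e_k$ is controlled by $\mathcal Y$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:S}]
For fixed $x_j$, $j\neq k$, the function $F=|\Psi|$ of $x_k$ vanishes on the balls of radius $r_0$ around the $x_j$. Consider a ray from $x_j$ inside its Voronoi cell. Along it, Cauchy--Schwarz gives $F(s)^2\le r_0^{-1}\int|F'(s')|^2s'^2\,ds'$. Multiplying by $s^{-2}$ and integrating over $s>r_0$ yields Dyson's bound
\[
\int\big|\nabla_k|\Psi|\big|^2\ge r_0^2\,\langle d_k^{-4}\rangle .
\]
For (i), apply Proposition~\ref{prop:coerc} with diameter $1$, $V=0$ and $R=\infty$ to vectors that respect a larger diameter $r_0$. With \eqref{eq:pointwise} we get
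\[
H_N-NE\ge\sum_k\big(c\,r_0^2d_k^{-4}-Ce^{-cd_k}\big),
\]
where $c,C$ do not depend on $r_0$. This gives \eqref{eq:S} for large $r_0$, and adding $V\ge0$ preserves it. For (ii), use the same bound for the given $r_0$ and $V=0$. Then add $\sum_{j<k}V(x_j-x_k)\ge\frac12C_0\sum_ke^{-c_0d_k}$.
\end{proof}

\subsection{The commutator}\label{sec:comm}

We prove Proposition~\ref{prop:comm}, in the setting of Section~\ref{sec:ops}. Let $\Psi$ and $\Phi$ be normalized vectors in the range of $P_K$, with particles $1,\dots,n$ and $2,\dots,n$ respectively. All estimates are uniform in $\Psi$ and $\Phi$.

By Lemma~\ref{lem:loc}, both are $R/8$-localized up to $O(N^{-\infty})$ in the norm $\|\cdot\|_+$. Everything else below is polynomially bounded in $N$. We therefore treat them as localized and omit the resulting errors. In the regions where we use them, the splittings then just sort the mesons according to the nearest particle, and they commute with the $D_k$.

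\medskip
\noindent\textit{Step 1. A priori bounds.} Let $d'=\min_{k\ge3}|x_2-x_k|$ and $\mathcal A=\{|r|\le2R,\ d'\ge20R\}$. Only $\tO(1)$ particles fit within distance $C_1R$ of a given one. So \eqref{eq:apriori} and symmetry give
\begin{equation}\label{eq:pairprob}
\int_{|r|\le C_1R}\big(|\Psi|^2+|D_1\Psi|^2+|D_2\Psi|^2+e_1+e_2\big)=\tO(N^{-3}).
\end{equation}
On $\mathcal A$, each of the particles $1,2$ is the only one within distance $2R$ of the other. The copies of $\mathcal A$ obtained by relabeling one of them are thus disjoint. This gives a bound without logarithms,
\begin{equation}\label{eq:sharp}
\int_{\mathcal A}(e_1+e_2)\lesssim N^{-3}.
\end{equation}

For $I$ and $\mathcal O$ as in Lemma~\ref{lem:split}, and $\Theta$ vanishing outside $\mathcal O$, we have
\begin{equation}\label{eq:exteq}
q^{\ext}(I\Psi,\Theta)=\langle IL_n\Psi,\Theta\rangle+O(N^{-\infty})\|\Theta\|_+ .
\end{equation}
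Let $h$ be a cutoff that vanishes outside $\mathcal O$. Taking $\Theta=h^2I\Psi$ and using \eqref{eq:IMS}, we get
\begin{equation}\label{eq:cacc}
q^{\ext}(hI\Psi)\le\|hL_n\Psi\|\,\|h\Psi\|+\sum_k\|(\nabla_kh)\Psi\|^2+O(N^{-\infty}).
\end{equation}
Note that $NL_n\Psi$ is again a bounded vector in the range of $P_K$. Both summands of $q^{\ext}$ are non-negative. The same statements hold for $\Phi$.

\medskip
\noindent\textit{Step 2. Definition of $\fb_*(f)$.} For a small fixed $P_0>0$, define the exact polaron wave packet
\[
F(x)=(2\pi)^{-3/2}\int_{|P|\le P_0}\widehat{f_N}(P)\,e^{iP\cdot x}\,\tau_x\psi(P)\,dP .
\]
We have $\int|\widehat{f_N}||P|^s\lesssim N^{-3/2-s}$. The analyticity of $\psi(P)$ and \eqref{eq:kappaZ} therefore give
\begin{equation}\label{eq:F}
\begin{gathered}
|F-f_N\psi_x|+|D_1F-f_ND_1\psi_x|\lesssim N^{-5/2},\\
\|F-f_N\psi_x\|+\|N^2L_1F-(-\kappa\Delta f)_N\psi_x\|\to0 .
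\end{gathered}
\end{equation}
Let $\bth=\prod_{k\ge2}\theta_R(x_1-x_k)$, and define $\fb_*(f)$ by
\[
\langle\fb_*(f)\Psi,\Phi\rangle=\langle\bth I_1\Psi,F\otimes\Phi\rangle .
\]
By \eqref{eq:apriori}, $\|(1-\bth)\Psi\|^2+\sum_k\|(\nabla_k\bth)\Psi\|^2=\tO(N^{-2})$. With \eqref{eq:F}, and \eqref{eq:cacc} for $h=\bth$, this proves the first two assertions.

Now take $\Theta=\bth F\otimes\Phi$ in \eqref{eq:exteq}, and move $\bth$ to the other argument by \eqref{eq:green}. Using the symmetry in the particles $2,\dots,n$, we find
\begin{equation}\label{eq:Delta}
\big\langle(\fb_*(f)L_n-L_{n-1}\fb_*(f))\Psi,\Phi\big\rangle=N^{-2}\langle\fb(-\kappa\Delta f)\Psi,\Phi\rangle+(n-1)\mathcal K+o(N^{-2}),
\end{equation}
where
\[
\mathcal K=\int\prod_{k\ge3}\theta_R(x_1-x_k)\;\nabla\theta_R(r)\cdot j(I_1\Psi,F\otimes\Phi).
\]
We have to compute $\mathcal K$ up to $o(N^{-3})$.

\medskip
\noindent\textit{Step 3. Isolating the pair.} Let $\eta=\theta(d'/(20R))$. By \eqref{eq:apriori} for $\Phi$, the norms of $F\otimes\Phi$ and $D(F\otimes\Phi)$ over $\{|r|\le2R,\ d'\le40R\}$ are $\tO(N^{-5/2})$. By \eqref{eq:pairprob}, we may thus replace the product in $\mathcal K$ by $\eta$, at a cost of $\tO(N^{-4})$.

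On the support of $\eta$ we split off the cell of particle $2$. This does not change the current, by \eqref{eq:current}. Write $I_2\Phi=\psi_{x_2}\otimes w_\Phi+\Phi^\perp$, and set
\[
\Upsilon=\eta\,f_N(x_2)\,w_\Phi .
\]
This is a function of $x_2$ with values in the $(n-2)$-particle space. By \eqref{eq:apriori}, and by \eqref{eq:cacc} for $\Phi$ with $h=\eta$,
\begin{equation}\label{eq:Ups}
\|\Upsilon\|\lesssim N^{-3/2},\qquad\|\nabla_2\Upsilon\|=\tO(N^{-5/2}),\qquad(1\otimes q_{n-2})(\Upsilon)=\tO(N^{-4}).
\end{equation}
Put $j(\Xi',\Xi;\Upsilon)=(D\Xi',\Xi\otimes\Upsilon)-(\Xi',D\Xi\otimes\Upsilon)$. By \eqref{eq:F}, and by \eqref{eq:pointwise} and \eqref{eq:apriori} for $\Phi$, the vectors $\eta F\otimes I_2\Phi$ and $\eta D(F\otimes I_2\Phi)$ equal $\psi_{12}\otimes\Upsilon$ and $D\psi_{12}\otimes\Upsilon$, up to $\tO(N^{-5/2})$ in $L^2(|r|\le2R)$. Hence
\begin{equation}\label{eq:K1}
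\mathcal K=\int\nabla\theta_R\cdot j(\cI\Psi,\psi_{12};\Upsilon)+\tO(N^{-4}).
\end{equation}

\medskip
\noindent\textit{Step 4. Green's identity.} We show that
\begin{equation}\label{eq:wronski}
\int\nabla\theta_R\cdot j(\cI\Psi,\fs^\flat;\Upsilon)=\tO(N^{-7/2}).
\end{equation}
Let $I_{12}$ be a splitting with $\sin\vartheta=1$ for $|y-x_2|\le5R$ and $\cos\vartheta=1$ for $|y-x_2|\ge6R$. Lemma~\ref{lem:split} applies to it with $m=2$ and $\mathcal O=\{|r|<\frac92R,\ d'>9R\}$. Put
\[
\hat\Psi=I_{12}\Psi,\qquad\Theta=(1-\theta_R)\fs\otimes\Upsilon .
\]
Then $\|\Theta\|=\tO(N^{-3/2})$. By \eqref{eq:exteq}, and \eqref{eq:pairprob} for $NL_n\Psi$, we have $q^{\ext}(\hat\Psi,\Theta)=\tO(N^{-4})$.

The cutoff $h=(1-\theta_{2R}(r))\,\theta(d'/(10R))$ equals one on the support of $\Theta$. By \eqref{eq:cacc} and \eqref{eq:pairprob}, $q^{\ext}(h\hat\Psi)=\tO(N^{-3})$. Cauchy--Schwarz for the non-negative form $q_{n-2}$ and \eqref{eq:Ups} give
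\[
(1\otimes q_{n-2})(\hat\Psi,\Theta)=(1\otimes q_{n-2})(h\hat\Psi,\Theta)=\tO(N^{-3/2}N^{-2}).
\]
It follows that $(q_2\otimes1)(\hat\Psi,\Theta)=\tO(N^{-7/2})$.

In this expression we move the factor $(1-\theta_R)\Upsilon$ to the first argument, as in \eqref{eq:green}. Expanding $\Upsilon$ in a basis and approximating the coefficients by test functions, the resulting form is a limit of sums of terms $q_2(\Xi,\fs)$ with compactly supported $\Xi$. These vanish by \eqref{eq:s}, after averaging $\Xi$ over translations. The terms containing $\nabla_2\Upsilon$ are $\tO(N^{-4})$, by \eqref{eq:pairprob} and \eqref{eq:Ups}. What remains is $-\int\nabla\theta_R\cdot j(\hat\Psi,\fs;\Upsilon)$.

Finally we apply $\cI$ to the two-particle factor, which preserves the current. Since $\Psi$ is localized, $(\cI\otimes1)\hat\Psi$ equals $\cI\Psi$ with a vacuum factor inserted in the third place. So only $\fs^\flat$ contributes, and \eqref{eq:wronski} follows.

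\medskip
\noindent\textit{Step 5. The scattering length.} We subtract \eqref{eq:wronski} from \eqref{eq:K1}. Since $\fs^\flat=\psi_{12}+\xi^\flat+O(e^{-cR})$,
\[
\mathcal K=-\int\nabla\theta_R\cdot j(\cI\Psi,\xi^\flat;\Upsilon)+o(N^{-3}).
\]
Now we insert \eqref{eq:pair}. The integrand is supported in $\mathcal A$. By \eqref{eq:sharp}, \eqref{eq:Ups} and Lemma~\ref{lem:flux}, the error is at most
\[
\frac CR\Big(\int_{\mathcal A}(e_1+e_2)\Big)^{1/2}\big(\|\xi^\flat\|_{L^2(\Sigma_R)}+\|D\xi^\flat\|_{L^2(\Sigma_R)}\big)\|\Upsilon\|=o(N^{-3}).
\]
The main term is $\int\sigma_R\,(w_{12},\Upsilon)$. Here $(w_{12},w_\Phi)=(w_1,\Phi)+O(|w_1||\Phi^\perp|)$, and the last error contributes $\tO(N^{-4})$. Thus
\[
\mathcal K=\int\sigma_R(r)\,\eta\,f_N(x_2)\,(w_1,\Phi)+o(N^{-3}).
\]

Let $a_R=\int\sigma_R$, so that $a_R\to8\pi\kappa\fa$. The function $\sigma_R-a_Rm_R$ has mean zero and $L^2$ norm $o(1/R)$. We apply Poincar\'e's inequality in $x_1$ on the ball $|r|\le2R$. Replacing $\sigma_R$ by $a_Rm_R$ then costs at most
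\[
o(1)\Big(\int_{\mathcal A}|\nabla_1w_1|^2\Big)^{1/2}\|f_N\|_\infty=o(N^{-3}),
\]
again by \eqref{eq:sharp}. As in Step 3, we may now remove $\eta$ and replace $f_N(x_2)$ by $f_N(x_1)$. By symmetry,
\begin{equation}\label{eq:K2}
(n-1)\mathcal K=a_R\int f_N(x_1)\sum_{k\ge2}m_R(x_1-x_k)\,(w_1,\Phi)+o(N^{-2}).
\end{equation}

\medskip
\noindent\textit{Step 6. Passage to the macroscopic scale.} We can write $m_R-m_{\varepsilon N}=\operatorname{div}\mathsf E$ with a radial field $\mathsf E$ that satisfies
\[
|\mathsf E(x)|\lesssim(R^2+|x|^2)^{-1}\id(|x|\le\varepsilon N).
\]
Then $\|\mathsf E\|_{L^2}^2\lesssim1/R$. The convolution $|\mathsf E|*|\mathsf E|$ is bounded by $C|x|^{-1}\id(|x|\le2\varepsilon N)$, and hence by $C\varepsilon N|x|^{-2}$. Hardy's inequality, \eqref{eq:pointwise} and \eqref{eq:apriori} give
\[
\Big\|\sum_{k\ge2}\mathsf E(x_1-x_k)\,\Phi\Big\|^2\lesssim\frac NR+\varepsilon N^3\big\langle\Phi,|x_2-x_3|^{-2}\Phi\big\rangle\lesssim N(R^{-1}+\varepsilon),
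\]
where the norm on the left includes the integral over $x_1$. Also $\|\nabla_1(\bar f_Nw_1)\|\lesssim N^{-5/2}$. Integrating by parts in $x_1$, we may therefore replace $m_R$ by $m_{\varepsilon N}$ in \eqref{eq:K2}. The error is $O(N^{-2}(R^{-1/2}+\varepsilon^{1/2}))$.

After rescaling, the integral becomes $N^{-2}\langle\mathfrak n_\varepsilon(f)\Psi,\Phi\rangle$. For fixed $\varepsilon$ the operators $\mathfrak n_\varepsilon(f)$ are uniformly bounded, so $a_R$ may be replaced by its limit. Together with \eqref{eq:Delta}, this proves Proposition~\ref{prop:comm}.\qed

\appendix

\section{Initial states}

\begin{proof}[Proof of Proposition~\ref{prop:initial}]
Let $\Lambda$ be as in \eqref{eq:Lambda}. We first show that scalar functions $h\in H^1$ supported in $\{\min_kd_k\ge r_1\}$ satisfy
\begin{equation}\label{eq:trial}
q_N(h\Lambda)\le\sum_k\|\nabla_kh\|^2+C\sum_k\int e^{-cd_k}|h|^2 .
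\end{equation}
Let $\Lambda_k$ be the $k$th factor of $\Lambda$. It is real, normalized and rotation invariant about $x_k$. Hence $(\Lambda_k,\nabla_j\Lambda_k)=0$ and $(\Lambda_k,a(\beta_k)\Lambda_k)=0$. So the terms linear in $\nabla h$ vanish, and $|\nabla_j\Lambda|^2=\sum_k|\nabla_j\Lambda_k|^2$.

Each factor contributes its one-particle energy, together with terms containing $\partial_s\psi^s$ at $s=d_k/40$. These are $O(e^{-cd_k})$ by Lemma~\ref{lem:polaron}(ii). The remaining terms couple two different particles or clouds, through $\nu$, $\tilde v$ or $\tilde V$. They are $O(e^{-c|x_j-x_k|})$. Now \eqref{eq:pack} gives \eqref{eq:trial}.

Take $h=\prod_ku_N(x_k)\theta(d_k/r_1)$ with $u_N=N^{-3/2}u(\cdot/N)$. Under the probability measure $\prod_k|u_N(x_k)|^2$, the expectation of $\sum_ke^{-cd_k}$ is at most $CN^2\|u_N\|_{L^4}^4\lesssim1/N$. It follows that $\|h\|\to1$, and that the right side of \eqref{eq:trial} is $O(1/N)$. So $\Psi_N=\mathcal U_Nh\Lambda/\|h\|$ satisfies the energy condition in \eqref{eq:hyp}.

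With $R=(\log N)^2$, the event $\{\min_kd_k\le40R\}$ has probability $\tO(1/N)$. By Lemma~\ref{lem:polaron}(ii), $\Psi_N$ is therefore within $o(1)$, in norm, of
\[
\id\big(\min_kd_k>40R\big)\prod_ku_N(x_k)\,\bigotimes_k\tau_{x_k}W(B)\psi^R .
\]
Consider two admissible configurations that differ only in the first particle, with $|x_1-x_1'|>2R$. The overlap of their Fock vectors is $|(\Omega,W(B)\psi^R)|^2$, which tends to $Z$. For bounded $f\in L^2$, the region $|x_1-x_1'|\le2R$ contributes $O(R^3N^{-3})$ to $\langle f,\gamma^{(1)}_{\Psi_N}f\rangle$. Hence this quantity tends to $Z|\langle f,u\rangle|^2$, which is the second condition in \eqref{eq:hyp}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} Z.~Ammari and M.~Falconi. Bohr's correspondence principle for the renormalized Nelson model. \emph{SIAM J. Math. Anal.} 49, 5031--5095 (2017).

\bibitem{AN} Z.~Ammari and F.~Nier. Mean field limit for bosons and infinite dimensional phase-space analysis. \emph{Ann. H. Poincar\'e} 9, 1503--1574 (2008).

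\bibitem{BOS} N.~Benedikter, G.~de Oliveira and B.~Schlein. Quantitative derivation of the Gross--Pitaevskii equation. \emph{Comm. Pure Appl. Math.} 68, 1399--1482 (2015).

\bibitem{Bley} G.\,A.~Bley. Absence of binding in the Nelson and piezoelectric polaron models. arXiv:1610.09700.

\bibitem{BK} C.~Brennecke and W.~Kroschinsky. Derivation of the Gross--Pitaevskii dynamics through renormalized excitation number operators. arXiv:2407.10650.

\bibitem{BS} C.~Brennecke and B.~Schlein. Gross--Pitaevskii dynamics for Bose--Einstein condensates. \emph{Anal. PDE} 12, 1513--1596 (2019).

\bibitem{BM} M.~Brooks and D.~Mitrouskas. Adiabatic Klein--Gordon dynamics for the renormalized Nelson model. arXiv:2509.14226.

\bibitem{Can} J.\,T.~Cannon. Quantum field theoretic properties of a model of Nelson: domain and eigenvector stability for perturbed linear operators. \emph{J. Funct. Anal.} 8, 101--152 (1971).

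\bibitem{CM} E.~C\'ardenas and D.~Mitrouskas. The renormalized Nelson model in the weak coupling limit. arXiv:2412.01670.

\bibitem{CHPS} T.~Chen, C.~Hainzl, N.~Pavlovi\'c and R.~Seiringer. Unconditional uniqueness for the cubic Gross--Pitaevskii hierarchy via quantum de Finetti. \emph{Comm. Pure Appl. Math.} 68, 1845--1884 (2015).

\bibitem{DG} J.~Derezi\'nski and C.~G\'erard. Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians. \emph{Rev. Math. Phys.} 11, 383--450 (1999).

\bibitem{Dys} F.\,J.~Dyson. Ground-state energy of a hard-sphere gas. \emph{Phys. Rev.} 106, 20--26 (1957).

\bibitem{ESY} L.~Erd\H os, B.~Schlein and H.-T.~Yau. Derivation of the Gross--Pitaevskii equation for the dynamics of Bose--Einstein condensate. \emph{Ann. Math.} 172, 291--370 (2010).

\bibitem{FLLM} M.~Falconi, J.~Lampart, N.~Leopold and D.~Mitrouskas. Renormalized Bogoliubov theory for the Nelson model. arXiv:2305.06722.

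\bibitem{FLST} R.\,L.~Frank, E.\,H.~Lieb, R.~Seiringer and L.\,E.~Thomas. Stability and absence of binding for multi-polaron systems. \emph{Publ. Math. IH\'ES} 113, 39--67 (2011).

\bibitem{Gla} R.\,T.~Glassey. On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations. \emph{J. Math. Phys.} 18, 1794--1797 (1977).

\bibitem{GLL} M.~Griesemer, E.\,H.~Lieb and M.~Loss. Ground states in non-relativistic quantum electrodynamics. \emph{Invent. Math.} 145, 557--595 (2001).

\bibitem{GW} M.~Griesemer and A.~W\"unsch. On the domain of the Nelson Hamiltonian. \emph{J. Math. Phys.} 59, 042111 (2018).

\bibitem{Lam} J.~Lampart. The resolvent of the Nelson Hamiltonian improves positivity. arXiv:2010.03235.

\bibitem{LNR} M.~Lewin, P.\,T.~Nam and N.~Rougerie. Derivation of Hartree's theory for generic mean-field Bose systems. \emph{Adv. Math.} 254, 570--621 (2014).

\bibitem{LL} E.\,H.~Lieb and M.~Loss. \emph{Analysis}. Second edition, American Mathematical Society (2001).

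\bibitem{MM} O.~Matte and J.\,S.~M\o ller. Feynman--Kac formulas for the ultra-violet renormalized Nelson model. \emph{Ast\'erisque} 404 (2018).

\bibitem{Miy} T.~Miyao. On the semigroup generated by the renormalized Nelson Hamiltonian. arXiv:1803.08659.

\bibitem{Nel} E.~Nelson. Interaction of nonrelativistic particles with a quantized scalar field. \emph{J. Math. Phys.} 5, 1190--1197 (1964).

\bibitem{Pic} P.~Pickl. Derivation of the time dependent Gross--Pitaevskii equation with external fields. \emph{Rev. Math. Phys.} 27, 1550003 (2015).

\bibitem{Pol1} S.~Polzer. Renewal approach for the energy-momentum relation of the Fr\"ohlich polaron. arXiv:2206.14425.

\bibitem{Pol2} S.~Polzer. Lower bound on the energy-momentum relation of the polaron. arXiv:2607.05286.

\bibitem{Teu} S.~Teufel. Effective $N$-body dynamics for the massless Nelson model and adiabatic decoupling without spectral gap. \emph{Ann. H. Poincar\'e} 3, 939--965 (2002).

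\bibitem{TV} A.~Triay and F.\,L.\,A.~Visconti. Derivation of the 3D quintic Gross--Pitaevskii equation. arXiv:2602.06481.

\end{thebibliography}

\end{document}
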